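\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algo}{Algorithm}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}
\newcommand{\opt}{\operatorname{opt}}

\title{Strongly Polynomial Network Flow Optimization for\\ Structured Sparsity in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the proximal operator of a weighted sum of $\ell_\infty$-norms over overlapping groups of variables. Mairal, Jenatton, Obozinski and Bach showed that it can be computed exactly by network flow techniques. For arbitrary real data, the best known number of operations has remained quadratic in the size $m$ of the group structure in the worst case. We give a deterministic algorithm that computes it exactly with $m^{1+o(1)}$ arithmetic operations and comparisons, with no dependence on the magnitude or precision of the data. The exponent is optimal. The main step is of independent interest: we compute a maximum flow in any network with $m$ arcs and real capacities in $m^{1+o(1)}$ operations, improving the strongly polynomial bound $O(nm)$. Total variation denoising and least-squares isotonic regression on arbitrary graphs are solved within the same bound.
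\end{abstract}

\noindent\textbf{Keywords:} proximal methods, structured sparsity, network flow optimization, strongly polynomial algorithms, dynamic graph algorithms.

\section{Introduction}
Structured sparse models encode prior knowledge about which variables should vanish together. Given a family $\G$ of nonempty subsets of $\{1,\dots,p\}$ and positive weights $\eta_g$, a common regularizer is $\Omega(w)=\sum_{g\in\G}\eta_g\|w_g\|_\infty$. A proximal gradient method with this regularizer must solve, at every iteration,
\begin{equation}\label{eq:prox}
\min_{w\in\R^p}\ \tfrac12\|u-w\|_2^2+\lambda\Omega(w),\qquad u\in\R^p,\ \lambda>0 .
\end{equation}

The main result of \citet{mairal} is that (\ref{eq:prox}) can be solved exactly in polynomial time for any overlap of the groups. Let $n=p+|\G|$ and $m=p+\sum_g|g|$. Their algorithm solves up to $n$ maximum flow problems on graphs of size $O(m)$, and parametric flow techniques give $O(nm\log n)$ operations. These bounds hold for all real inputs. By contrast, when the groups are disjoint, $O(m)$ operations suffice. We show that overlap costs only a subpolynomial factor. Our contributions are the following.
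\begin{itemize}
\item We solve (\ref{eq:prox}) exactly and deterministically in $m^{1+o(1)}$ operations, for all groups and all real $u$, $\lambda$ and $\eta_g$ (Theorem~\ref{thm:prox}). Reading the input already takes order $m$ operations.
\item We compute a maximum flow with real capacities in $m^{1+o(1)}$ operations. More generally, we do so for minimum cost flows with real capacities and supplies and polynomially bounded integer costs (Theorem~\ref{thm:flow}). Improving $O(nm)$ by any polynomial factor was a long-standing open problem \citep[see][]{dosv}.
\item We obtain the same bound for total variation denoising and isotonic regression on arbitrary graphs (Corollary~\ref{cor:tv}).
\end{itemize}
These are complexity results. The subpolynomial factors are large, and we make no claim of practical speed.

\subsection{Notation}
An \emph{operation} is an addition, subtraction, multiplication, division or comparison of real numbers, or an ordinary operation on a machine word. On rational inputs, all numbers in our algorithms have polynomial encoding length, so the algorithms are strongly polynomial.

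For a vector $b$ and a set $K$, we write $b(K)=\sum_{v\in K}b_v$, and $(x)_+=\max(x,0)$. In a directed graph $G=(V,E)$, a \emph{flow} is any vector $f\in\R^E$; sign constraints are always stated. Its divergence $\partial f$ is outflow minus inflow. The flow \emph{routes} $d$ if $\partial f=d$, and is a \emph{circulation} if $\partial f=0$. Connectivity, paths and distances ignore directions. Given positive lengths $\ell_e$, we put
\[
\|f\|=\sum_e\ell_e|f_e|,\qquad \opt(d)=\min\{\|f\|:\partial f=d\}.
\]
We assume that $m$ exceeds a suitable constant, padding the instance if necessary.

Section~\ref{sec:related} reviews earlier work and states the results that we use. Section~\ref{sec:core} presents our main tool. Sections~\ref{sec:flow} and~\ref{sec:prox} apply it to flows and to the proximal operator, and Section~\ref{sec:ccl} concludes. The proofs are in the appendices.

\section{Proximal Operators and Network Flows}\label{sec:related}
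Exact algorithms for (\ref{eq:prox}) come in two kinds, according to whether their number of operations depends on the numerical data.

\subsection{Weakly Polynomial Approaches}
The level sets of the solution are minimum cuts \citep{hochbaum,chambolle,bach}. For integer data bounded by $M$, bisection on the level and the flow algorithms of \citet{ckl} and \citet{brand} therefore solve (\ref{eq:prox}) in time $m^{1+o(1)}\log^{O(1)}M$. This is almost linear for data with few digits. It gives no bound for real data, and it is at least quadratic when the weights range over $\Omega(m)$ orders of magnitude.

\subsection{Strongly Polynomial Approaches}
The algorithm of \citet{mairal} is an instance of the decomposition method of \citet{groenevelt}. The reduction of \citet{hh} to parametric flow \citep{ggt} takes $O(nm\log(2+n^2/m))$ operations. Even for a single maximum flow, the best general bound has been $O(nm)$ \citep{krt,orlin13}. \citet{dosv} improve it in structured cases, to $n^{\omega+o(1)}$ for bipartite and closure networks, with $\omega$ the matrix multiplication exponent, and to $m^{1+o(1)}W$ for treewidth $W$. Neither bound is subquadratic on general sparse graphs. \citet{kp} parallelize their method.

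These last algorithms treat one numerical scale after another and contract arcs with large flow, following \citet{tardos} and \citet{orlin93}. Their bottleneck is the reachability information needed to compress the graph at each scale. We keep the contraction scheme but compute no reachability. Instead, a single interior point iterate is carried through all the scales. The closest idea that we know is the algorithm of \citet{cklmp} for incremental strongly connected components, which also contracts arcs on which an interior point method has placed much flow.

\subsection{Data Structures from the Literature}
Let $m\le N\le m^{O(1)}$. Numbers below are multiples of $N^{-O(1)}$ bounded by $N^{O(1)}$. The three facts are deterministic and hold for some $\gamma=N^{o(1)}$, which we take to be a power of two with $\gamma\ge\log_2N$. The first two concern graphs of maximum degree three with $O(m)$ vertices and edges. They allow polynomially many operations after an initialization in time $m\gamma$.

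\begin{fact}[Tree cover; \citealp{cklmp}, Theorem 4.1]\label{fact:cover}
Under edge insertions and deletions, one can explicitly maintain a forest $F$, in amortized time $\gamma$ per update, with the following properties. Its nodes are copies of vertices. Each of its edges is a copy of an edge, or has length zero and joins two copies of one vertex. Every vertex and edge has at most $\gamma$ copies. Any two vertices at finite distance $D$ have copies joined in $F$ by a path of length at most $\gamma D$.
\end{fact}
The cited theorem, which builds on \citet{kmp}, treats one distance scale. We take the union of its forests over the $O(\log N)$ scales that are powers of two.

\begin{fact}[Min-ratio cycles; \citealp{cklmp}]\label{fact:cycle}
Let each edge also have a gain $h_e$, and fix $\kappa,\zeta\in(0,1)$. One can implicitly maintain a circulation, initially zero, under two operations of amortized time $\gamma$.
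\begin{itemize}
\item \textnormal{\texttt{Update}}$(e)$ returns the value of the circulation on $e$ and replaces $\ell_e$ and $h_e$.
\item \textnormal{\texttt{Step}} either certifies that
\begin{equation}\label{eq:stat}
|h^\top\Delta|\le\kappa\|\Delta\|\quad\text{for every circulation }\Delta,
\end{equation}
or adds a circulation $\Delta$ with $\|\Delta\|\le\zeta$ and $h^\top\Delta\ge\kappa\zeta/(2\gamma)$. It reports every edge whose value has moved by more than $\zeta/\ell_e$ since it was last updated or reported. Amortized, it reports at most $\gamma$ edges.
\end{itemize}
\end{fact}
This is their fully dynamic min-ratio cycle structure, with the flow stored in dynamic trees as in their solver. Our gains are their gradients with the sign reversed. \citet{kmps} give a simpler construction of such a structure.

\begin{fact}[Small integer data; \citealp{brand}]\label{fact:static}
A minimum cost flow problem with $k\le N^{O(1)}$ arcs and integer data bounded by $N^{O(1)}$ can be solved exactly, with an integer flow, in time $k\gamma$.
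\end{fact}

\section{Detection of Tight Arcs}\label{sec:core}
Both applications reveal the input one scale at a time, and ask which arcs must be tight at the optimum. We now solve this online problem. The cost of a scale is proportional to the number of vertices that matter at that scale, plus a share of one global budget.

\subsection{Graph Model}
Let $G$ be connected, with at most $m$ vertices and $m$ arcs. Let $N$ be a power of two with $100m\le N\le m^{O(1)}$. The arcs have costs $c_e\in[-1,1]$ that are multiples of $1/N$. A potential $y\in\R^V$ gives the arc $e=(i,j)$ the slack $s_e=c_e+y_j-y_i$, so that
\begin{equation}\label{eq:slack}
s^\top f=c^\top f-y^\top\partial f .
\end{equation}
The arc is \emph{tight} if $s_e=0$. We call $y$ \emph{admissible} if $\|y\|_\infty\le1$ and every slack lies in $\{0\}\cup[1/N,3]$. We fix an admissible $y$, unknown to the algorithm. The algorithm maintains a growing set $Z$ of \emph{free} arcs, initially any given set of tight arcs.

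\begin{definition}[Requests]\label{def:req}
A \emph{request} is a pair $(d,a)$ of integer vectors on $V$, each with sum zero, such that $\|d\|_1\le N^{42}$ and $\|a\|_1\le N$. Its \emph{size} $k\ge1$ is the number of vertices at which $d$ or $a$ is nonzero. It is \emph{valid} if $a^\top y=0$ and
\[
\|\partial f-(d-\mu^*a)\|_1\le N^3
\]
for some integer $|\mu^*|\le N^{42}$ and some flow $f$ that is supported on tight arcs and nonnegative outside $Z$.
\end{definition}
Neither $f$ nor $\mu^*$ is given to the algorithm. For maximum flow we only need $a=0$. For the proximal operator, $\mu^*$ will represent an unknown threshold.

\begin{proposition}[Serving requests]\label{prop:core}
Algorithm~\ref{alg:serve} serves online any sequence of valid requests of total size at most $N$, in $(m+\text{total size})N^{o(1)}$ operations. It adds only tight arcs to $Z$. After it has served $(d,a)$, there is a real $\bar\mu$ such that
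\begin{equation}\label{eq:post}
|d(K)-\bar\mu\,a(K)|\le N^{16}\quad\text{for every component $K$ of }(V,Z).
\end{equation}
\end{proposition}

To describe the algorithm, replace each vertex by a path with one node per incident arc. The new arcs have cost zero and are free. Requests are placed on one node of each path, and they remain valid. We may thus assume maximum degree three. The parameters are
\begin{gather*}
J=\big\lceil\sqrt{\log N/\log\gamma}\,\big\rceil,\qquad \Lambda=\lceil N^{1/J}\rceil,\qquad \Gamma_j=(32\gamma^2)^{j+1},\qquad\Gamma=2\Gamma_J,\\
\kappa=\frac1{4\Gamma},\qquad\epsilon=\frac\kappa{4\gamma},\qquad\zeta=\frac{\epsilon}{16\gamma^2},\qquad U=N^4,\qquad \ell_0=N^{-46}.
\end{gather*}
Note that $J\le\gamma$, and that $\Lambda$, $\Gamma$ and $1/\zeta$ are $N^{o(1)}$.

The algorithm implicitly stores a flow $x$, initially $1$ on every arc and kept from one request to the next. We use the barrier $\phi(x)=\log x-1/x$. For an arc outside $Z$, the length $\ell_e$ is $\phi'(x_e)$, evaluated when the arc was last \emph{refreshed} and rounded to a multiple of $\ell_0$. Its gain is $h_e=\ell_e-c_e$. A free arc has $\ell_e=\ell_0$ and $h_e=-c_e$, and its flow is unconstrained. We run the structures of Facts~\ref{fact:cover} and~\ref{fact:cycle} on these lengths and gains.

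\subsection{Routing on the Tree Cover}\label{sec:routing}
For a set $T$ of vertices, take the smallest subforest of $F$ that connects those copies of vertices of $T$ that lie in a common tree. Cut it at these copies and at its branch nodes into edge-disjoint paths, called \emph{segments}. Replacing each segment by one edge, and identifying the copies of each vertex of $T$, gives a graph $H(T)$ with $O(\gamma|T|)$ edges.\footnote{This way of obtaining a vertex sparsifier from trees is described by \citet{kmp}.}

A flow on $H(T)$ gives each segment $\sigma$ a \emph{rate} $\rho_\sigma$, and thereby defines a flow on $G$. Its \emph{weight} is $\sum_\sigma|\rho_\sigma|L_\sigma$, where $L_\sigma$ is the length of $\sigma$. The weight is at least the norm of the flow on $G$. By path decomposition and Fact~\ref{fact:cover}, any demand $r$ supported on $T$ can be routed on $H(T)$ with weight at most $\gamma\opt(r)$.

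While serving a request of size $k$, we maintain an integer $\mu$ and a flow $\pi=\pi_0+\dots+\pi_J$ that routes $d-\mu a$. \emph{Level} $\pi_j$ is a set of edge-disjoint segments with integer rates. It has weight $W_j$, and $W=\sum_jW_j$.

\paragraph{Rebuilding.} \texttt{Rebuild}$(j)$ empties the levels $j,\dots,J$. It then sets $\pi_j$ to a minimum weight routing of $r_j=d-\mu a-\partial\sum_{i<j}\pi_i$ on $H(\operatorname{supp}r_j)$, using Fact~\ref{fact:static}. Immediately afterwards,
\begin{equation}\label{eq:rebuild}
W_j\le\gamma\Big(\opt(d-\mu a)+\sum_{i<j}W_i\Big).
\end{equation}

\paragraph{Repairing.} A segment is \emph{removed} when one of its edges leaves $F$ or is a copy of an arc being refreshed. Let $n_j$ count the removals from levels less than $j$ since the last rebuild of a level less than $j$. To \texttt{Repair} the routing, we call \texttt{Rebuild}$(j)$ for the largest $j\le J$ such that $n_i\le k\Lambda^{-i}$ for all $i\le j$.

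\paragraph{Pushing.} A \emph{push} by $\delta$ adds $\delta\pi$ to $x$ and $\delta$ to a clock $t$. It is performed lazily. A segment last \emph{flushed} or created at time $t_\sigma$ holds the pending amount $(t-t_\sigma)\rho_\sigma$, which counts as part of $x$. A flush writes this amount on the edges of the segment. A segment is flushed when $(t-t_\sigma)|\rho_\sigma|L_\sigma\ge\zeta$, and just before it is removed or discarded.

For every copy of an arc $e\notin Z$, we count the total absolute flow written on it since $e$ was last refreshed. One further counter collects these amounts for the copies that have left $F$. The arc is \emph{reported} when one of its counters reaches $\zeta/\ell_e$, or when \texttt{Step} reports it.

All of this is implemented with dynamic trees \citep{st} and a priority queue of flush times. Building $H(T)$ costs $|T|N^{o(1)}$ operations. A flush, a report, reading one $x_e$, and finding the segment of a given level through a forest edge each cost $N^{o(1)}$.

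\subsection{The Algorithm}
\begin{algo}[Serving a request $(d,a)$ of size $k$]\label{alg:serve}
Set $t=N^{-43}$ and $\hat\nu=-N^{42}$. Let $I$ be the set of integers in $[-N^{42},N^{42}]$. Throughout, $\mu$ is a median of $I$, and $\omega$ is the power of two in $[k/t,2k/t)$. Call \texttt{Rebuild}$(0)$, and repeat the following while $t<N^{-10}$.
\begin{enumerate}
\item \emph{Refresh} reported arcs $e\notin Z$ until none is left. That is, remove the segments through copies of $e$, read $x_e$, add $e$ to $Z$ if $x_e\ge U$, recompute $\ell_e$ and $h_e$, reset the counters of $e$, and update both data structures.
\item \emph{Center.} Call \texttt{Step}. If it produces a circulation, this is added to $x$, and the iteration ends.
\item If segments have been removed since the last rebuild, call \texttt{Repair}. Set
\[
\Theta=\hat\nu+h^\top\pi+\kappa W+3\omega .
\]
If $\Theta\le\omega$, go to step 6.
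\item \emph{Push.} If $W_j\le\Gamma_j\Theta$ for all $j$, push by the power of two $\delta$ with $\zeta/(2\Gamma)<\delta\Theta\le\zeta/\Gamma$, and end the iteration.
\item \emph{Shorten.} Call \texttt{Rebuild}$(j)$ for the least $j$ with $W_j>\Gamma_j\Theta$. If this divides $W_j$ by at least two, end the iteration.
\item \emph{Fail.} Let $T$ be the union of the supports of $d$ and $a$, and define
\[
Q(\mu')=\max\Big\{h^\top\pi'-\tfrac1{4\gamma}\operatorname{weight}(\pi')\ :\ \pi'\text{ routes }d-\mu'a\text{ on }H(T)\Big\}.
\]
Compute $Q(\mu)$ and $Q(\mu+1)$ by Fact~\ref{fact:static}. If $Q(\mu+1)\le Q(\mu)$, delete from $I$ all integers at least $\mu$. Otherwise delete all integers at most $\mu$. If $I$ is now empty, add $\omega$ to $\hat\nu$ and restore $I$ to its initial value. Call \texttt{Rebuild}$(0)$ with the new $\mu$.
\end{enumerate}
At the end, discard all segments.
\end{algo}

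Here is the idea. We measure progress by $\sum_{e\notin Z}(\phi(x_e)-s_ex_e)$, which can grow by only $O(m\log N)$ in total. Moving along the hidden flow $f$ of a valid request would increase it at rate about $\|f\|$, because $f$ is nonnegative and tight. We do not know $f$. But under (\ref{eq:stat}), every flow with the same divergence and norm at most $N^{o(1)}\|f\|$ makes almost the same progress, even if it runs backwards along arcs. So an approximately shortest \emph{undirected} routing suffices, and its movement is paid for by its progress.

The rate of progress involves the unknown number $d^\top y$. We replace it by a certified lower bound $\hat\nu$, as \citet{todd} do for the optimal value in Karmarkar's method. Failures lead to an increase of this bound, and the increase pays for them. Appendix~\ref{app:core} proves Proposition~\ref{prop:core}.

\section{Computation of Maximum Flows}\label{sec:flow}
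\begin{theorem}[Flows with real capacities]\label{thm:flow}
Consider a minimum cost flow problem with $m$ vertices and arcs, real supplies, capacities in $[0,\infty]$, and integer costs of absolute value $m^{O(1)}$. If it has an optimal flow, one can be computed deterministically in $m^{1+o(1)}$ operations. In particular, this bound holds for maximum flow and minimum cut with real capacities.
\end{theorem}

After the usual elimination of capacities, we are given supplies $b$. We round the largest sums $b(K)$ over the components of $(V,Z)$ to $O(\log N)$ digits and submit them as a request. By (\ref{eq:post}), the largest sum then drops by a polynomial factor, so each component takes part in at most two requests. When all sums vanish, $Z$ yields an optimal potential. A flow is recovered by repeating this computation with auxiliary costs that destroy many cycles at once. The details are in Appendix~\ref{app:flow}.

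\section{Computation of the Proximal Operator}\label{sec:prox}
\begin{theorem}[Main result]\label{thm:prox}
For arbitrary groups and arbitrary real $u$, $\lambda>0$ and $\eta_g>0$, the solution of (\ref{eq:prox}) can be computed exactly by a deterministic algorithm in $m^{1+o(1)}$ operations, where $m=p+\sum_{g\in\G}|g|$.
\end{theorem}
Using Theorem~\ref{thm:flow} inside the algorithm of \citet{mairal} would not be enough, because its cuts can be unbalanced. We cut instead at the exact median of the solution.

\subsection{Reduction to a Median}
Put $q_g=\lambda\eta_g$. For any $u\in\R^p$, let $z$ be the solution of
\begin{equation}\label{eq:aux}
\min_{z\in\R^p}\ \tfrac12\|u-z\|_2^2+\sum_{g\in\G}q_g\max_{j\in g}z_j .
\end{equation}
It is characterized by the existence of vectors $\xi^g\ge0$ such that
\begin{equation}\label{eq:kkt}
u-z=\sum_g\xi^g,\qquad \sum_j\xi^g_j=q_g,\qquad \xi^g\text{ is supported on }\operatorname*{arg\,max}_{j\in g}z_j .
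\end{equation}
The next lemma is known \citep[see][]{bach}; we include a proof in Appendix~\ref{app:prox}.

\begin{lemma}[Level sets]\label{lem:level}
(a) If $z$ solves (\ref{eq:aux}) for the vector $(|u_j|)_j$, then $w_j=\operatorname{sign}(u_j)(z_j)_+$ solves (\ref{eq:prox}).

(b) For any $\theta$, one maximum flow on a network of size $O(m)$ yields $S^+=\{j:z_j>\theta\}$ and $S^-=\{j:z_j<\theta\}$.

(c) The restriction of $z$ to $S^+$ solves (\ref{eq:aux}) for the nonempty sets $g\cap S^+$. Its restriction to $S^-$ solves (\ref{eq:aux}) for the groups contained in $S^-$.
\end{lemma}

It thus suffices to find the median $\theta^*$ of $z$. We assume that $p$ is odd, adding otherwise a variable that belongs to no group.

\subsection{Graph Model}
The network has a vertex for every variable and every group, and two vertices $\top$ and $\bot$. In this section and in Appendix~\ref{app:prox}, $n$ counts all these vertices. The arcs $(j,g)$ for $j\in g$, and the arcs $(j,\top)$ and $(\bot,j)$, have cost $0$. The arc $(\top,\bot)$ has cost $1$ and is free from the start. We choose $N=\Theta(m)$ and set
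\[
b_j=u_j,\quad a_j=1,\qquad b_g=-q_g,\quad a_g=0,\qquad a_\top=a_\bot=0.
\]
The hidden potential has $y_\top=1$, $y_\bot=0$ and $y_g=\max_{j\in g}y_j$. We let $y_j$ be $1$, $\tau$ or $0$ according as $z_j$ is greater than, equal to or less than $\theta^*$, where $\tau$ is chosen so that $\sum_jy_j=p/2$. Since $p$ is odd, $\tau\in[\frac1{2p},1-\frac1{2p}]$. Hence $y$ is admissible, and $(\top,\bot)$ is tight.

A \emph{cluster} is a component of the graph formed by the free arcs of cost zero. It is \emph{inner} if it contains neither $\top$ nor $\bot$. An inner cluster $K$ is \emph{weighted} if $a(K)>0$, and its \emph{mean} is then $b(K)/a(K)$. As long as the free arcs are tight, $y$ is constant on clusters. A weighted cluster then exists, because some $y_j$ equals $\tau$.

Let $\theta_0$ be a median of the means, chosen by a fixed rule. The \emph{deviation} of an inner cluster is $|b(K)/a(K)-\theta_0|$ if it is weighted, and $|b(K)|$ otherwise. Let $B$ be the largest deviation and $\beta=B/N^{40}$. An inner cluster is \emph{active} if its deviation is at least $\beta/N^2$. Let $k_0$ and $k_1$ be the numbers of active and of weighted clusters. Every cluster has a representative vertex, and $\top$ and $\bot$ represent their own clusters.

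\subsection{Computation of the Median}
\begin{algo}[One pass, starting from a set $Z$ of tight arcs]\label{alg:pass}
Initialize the data structures of Section~\ref{sec:core} afresh. While $B>0$, perform the following round.
\begin{enumerate}
\item At the representative of each active cluster $K$, let $d$ equal $(b(K)-\theta_0a(K))/\beta$ rounded toward zero. Choose $d_\bot$ so that $d$ has sum zero. All other entries are zero.
\item \emph{Full round.} If $k_1\le2k_0$, or if this is one of the first two rounds, serve $(d,\tilde a)$. Here $\tilde a$ is obtained by placing $2a(K)$ at the representative of every cluster $K$, and then subtracting $p$ at $\top$ and at $\bot$.
\item \emph{Light round.} Otherwise, record the \emph{guess} $|\theta^*-\theta_0|\le\beta$, and serve $(d,0)$.
\end{enumerate}
Return $\theta_0$.
\end{algo}

A full round searches for the threshold, but it touches every weighted cluster. A light round is cheaper, but its request may be invalid if its guess is wrong. We check the guesses afterwards, all together, by binary search with Lemma~\ref{lem:level}(b), in the manner of parametric search \citep{megiddo}. If some guess was wrong, we return to the set $Z$ that preceded the first wrong guess and start a new pass. We show in Appendix~\ref{app:prox} that this halves the number of weighted clusters.

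\begin{proposition}[Median]\label{prop:median}
The median $\theta^*$ can be computed in $m^{1+o(1)}$ operations.
\end{proposition}

We solve (\ref{eq:aux}) for all real $u$, which has the following consequence.

\begin{corollary}[Total variation and isotonic regression]\label{cor:tv}
On a graph with $m$ vertices and arcs, with real $u$ and real $q_{ij}>0$, both
\[
\min_w\ \tfrac12\|u-w\|_2^2+\sum_{(i,j)\in E}q_{ij}|w_i-w_j|
\quad\text{and}\quad
\min_w\big\{\tfrac12\|u-w\|_2^2:\ w_i\le w_j\ \text{for }(i,j)\in E\big\}
\]
can be solved exactly in $m^{1+o(1)}$ operations.
\end{corollary}

\section{Conclusion}\label{sec:ccl}
The proximal operator of a sum of $\ell_\infty$-norms can be computed exactly in an almost-linear number of operations, whatever the overlap and the data. The same holds for maximum flow. Our method does not cover real arc costs, or real weights in the quadratic term of (\ref{eq:prox}). For the dual norm $\Omega^*$ with real $\eta_g$, one maximum flow decides whether it exceeds a given value, but we do not compute it exactly within the same bound. These questions remain open, as does the design of a practical algorithm with our guarantee.

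\appendix

\section{Convergence Analysis of Algorithm~\ref{alg:serve}}\label{app:core}
For the current request, put $\nu=d^\top y$. Then $|\nu|\le N^{42}$, and $(d-\mu a)^\top y=\nu$ for every $\mu$. Define
\[
\Phi=\sum_{e\notin Z}\Big(\log\frac{x_e}{2U}-\frac1{x_e}-s_ex_e\Big),\qquad
\Psi=\Phi-t(\nu-\hat\nu)+12k\log t .
\]
A \emph{move} is a push or a centering step that changes $x$. Only moves change $x$. Every move $\Delta$ has $\|\Delta\|\le\zeta$; for a push this follows from $\delta W\le\delta\Gamma\Theta\le\zeta$.

We prove Lemmas~\ref{lem:acc} to~\ref{lem:pot} by one induction on the iterations, together with these invariants:
\begin{enumerate}
\item[(I1)] All free arcs are tight.
\item[(I2)] $N^{-2}\le x_e\le2U$ for all $e\notin Z$.
\item[(I3)] $\hat\nu\le\nu$. Moreover, if $\nu<\hat\nu+\omega$, then $\mu^*\in I$.
\end{enumerate}
Invariants (I1) and (I2) hold initially, and (I3) holds at the start of each request. By (I2), all lengths lie in $[\ell_0,2N^4]$, and rounding changes the length of an arc outside $Z$ by a relative amount of at most $\zeta$.

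\subsection{Accuracy of the Lengths}
\begin{lemma}\label{lem:acc}
During a move $\Delta$, every arc $e\notin Z$ satisfies $0<x_e\le2U$ and $|\phi'(x_e)-\ell_e|\le\epsilon\ell_e$. The move increases $\Phi$ by at least $h^\top\Delta+y^\top\partial\Delta-\epsilon\|\Delta\|$.
\end{lemma}
\begin{proof}
Let $\bar x_e<U$ be the value of $x_e$ at its last refresh. We bound $\ell_e|x_e-\bar x_e|$ at the end of step 1. Centering contributes at most $\zeta$, and flushed flow at most $(\gamma+1)\zeta$. Each of the at most $\gamma$ copies of $e$ lies in at most $J+1$ segments, so pending flow contributes at most $\gamma(J+1)\zeta$. The move adds at most $\zeta$. Thus $\ell_e|x_e-\bar x_e|\le6\gamma^2\zeta$ throughout the move.

The function $1/\phi'(x)=x^2/(1+x)$ is $1$-Lipschitz and at most $x$ on $(0,\infty)$. The bound by $x$ gives $|x_e-\bar x_e|\le\epsilon\bar x_e$, hence $0<x_e\le2U$. The Lipschitz bound gives $|\ell_e/\phi'(x_e)-1|\le7\gamma^2\zeta\le\epsilon/2$, hence $|\phi'(x_e)-\ell_e|\le\epsilon\ell_e$.

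By integration and (I1), $\Phi$ increases by at least $\sum_{e\notin Z}\ell_e\Delta_e-s^\top\Delta-\epsilon\|\Delta\|$. By (\ref{eq:slack}), this is the stated bound.
\end{proof}

\subsection{Correctness of the Lower Bound}
\begin{lemma}\label{lem:fail}
The algorithm preserves \textnormal{(I3)}.
\end{lemma}
\begin{proof}
A push does not increase $\omega$, so it preserves (I3). Consider a failure. Property (\ref{eq:stat}) was certified in step 2, and no length or gain has changed since. Thus any two flows with the same divergence satisfy
\begin{equation}\label{eq:two}
|h^\top f^1-h^\top f^2|\le\kappa(\|f^1\|+\|f^2\|).
\end{equation}
Since $\kappa<1/(4\gamma)$, the function $Q$ is finite. It is concave, being the value of a linear maximization problem with right-hand side affine in $\mu'$.

\emph{We first show that $Q(\mu)\le-\hat\nu-2\omega$.} Let $\pi$ and $W$ be as in step 3. Any $\pi'$ that routes $d-\mu a$ has weight at least $\opt(d-\mu a)$. By (\ref{eq:two}) and $\kappa\le1/(8\gamma)$,
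\[
Q(\mu)\le h^\top\pi+\kappa W-\frac{\opt(d-\mu a)}{8\gamma}
=\Theta-\hat\nu-3\omega-\frac{\opt(d-\mu a)}{8\gamma}.
\]
This suffices if $\Theta\le\omega$. Otherwise, step 5 left $W_j>\Gamma_j\Theta/2$, while $W_i\le\Gamma_i\Theta$ for $i<j$. As $\sum_{i<j}\Gamma_i\le\Gamma_j/(4\gamma)$, inequality (\ref{eq:rebuild}) gives $\opt(d-\mu a)\ge\Gamma_j\Theta/(4\gamma)\ge8\gamma\Theta$, which again suffices.

\emph{We next show that $Q(\mu^*)\ge-\nu-N^9$.} Let $f$ be the flow of Definition~\ref{def:req}. It remains nonnegative outside $Z$ as $Z$ grows. Cancelling cycles that agree with its signs, we may assume $\|f\|_\infty\le\|\partial f\|_1\le2N^{43}$. Free arcs then contribute at most $1$ to $\|f\|$. Since $s^\top f=0$, (\ref{eq:slack}) gives
\[
h^\top f=\sum_{e\notin Z}\ell_ef_e-y^\top\partial f\ \ge\ \|f\|-1-\nu-N^3 .
\]
Route the error $d-\mu^*a-\partial f$ on a spanning tree by a flow $f^0$. Then $\|f^0\|_\infty\le N^3$, so $\|f^0\|\le2N^8$ and $|h^\top f^0|\le2N^8+N^4$. Hence $f'=f+f^0$ routes $d-\mu^*a$, and $h^\top f'\ge\|f'\|-\nu-N^9$. Some flow on $H(T)$ routes the same demand with weight at most $\gamma\|f'\|$. By (\ref{eq:two}),
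\[
Q(\mu^*)\ge h^\top f'-\big(\kappa(1+\gamma)+\tfrac14\big)\|f'\|\ge-\nu-N^9 .
\]

Now suppose that $\nu<\hat\nu+\omega$. Since $\omega\ge1/t>N^{10}$, the two bounds give $Q(\mu^*)>Q(\mu)$. By concavity, every deleted integer $\mu'$ has $Q(\mu')\le Q(\mu)$, so $\mu^*$ is not deleted. Consequently, if $I$ becomes empty, then $\nu\ge\hat\nu+\omega$, and the increased $\hat\nu$ is still at most $\nu$.
\end{proof}

\subsection{Increase of the Potential}
\begin{lemma}\label{lem:pot}
During a request, $\Psi$ never decreases. Each move increases it by at least $\epsilon\zeta$, and each increase of $\hat\nu$ increases it by at least $k$. Invariants \textnormal{(I1)} and \textnormal{(I2)} are preserved.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:acc}, a centering move gains at least $\kappa\zeta/(2\gamma)-\epsilon\zeta=\epsilon\zeta$. For a push, $\Theta>\omega\ge1/t$ implies $\delta\le t$. Hence $12k\log(1+\delta/t)\ge6k\delta/t\ge3\omega\delta$, and $\Psi$ gains at least
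\[
\delta(h^\top\pi+\nu-\epsilon W)-\delta(\nu-\hat\nu)+3\omega\delta
=\delta\big(\Theta-(\kappa+\epsilon)W\big)\ge\frac{\delta\Theta}2\ge\epsilon\zeta ,
\]
where we used $W\le\Gamma\Theta$. Increasing $\hat\nu$ gains $t\omega\ge k$. Freeing an arc deletes a nonpositive term from $\Phi$. Nothing else changes $\Psi$.

At the start of a request $t(\nu-\hat\nu)\le1$, and later $t(\nu-\hat\nu)\ge0$ by (I3). Also $N^{-43}\le t\le2N^{-10}$. Therefore, between the start of the request and any later moment,
\begin{equation}\label{eq:budget}
0\le(\text{increase of }\Psi)\le(\text{increase of }\Phi)+O(k\log N).
\end{equation}
Initially $\Phi\ge-O(m\log N)$, and the requests have total size at most $N$. Thus $\Phi\ge-N^2$ at all times. Each of the three summands of each term of $\Phi$ is nonpositive. It follows that $1/x_e\le N^2$ and $s_ex_e\le N^2$ for $e\notin Z$. The first inequality completes (I2). The second shows that an arc with $x_e\ge U$ has $s_e\le N^{-2}$. Since $y$ is admissible, such an arc is tight, which gives (I1).
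\end{proof}

\subsection{Proof of Proposition~\ref{prop:core}}
Let $S$ be $m$ plus the total size of the requests. Sum (\ref{eq:budget}) over the requests and use $\Phi\le0$. The total increase of $\Psi$ is $O(S\log N)$. We bound each kind of work in turn.

\emph{Moves.} By Lemma~\ref{lem:pot}, there are $SN^{o(1)}$ moves.

\emph{Refreshes and removals.} A push creates pending flow of weight at most $\zeta$. Each flush triggered by the clock accounts for weight at least $\zeta$, and so does each report by a counter. So neither is more numerous than the pushes. Other flushes are charged to the creation of the segment. \texttt{Step} reports at most $\gamma$ arcs per call, amortized, and only when it makes a move. There are thus $SN^{o(1)}$ refreshes, and $SN^{o(1)}$ changes to $F$. A forest edge lies in at most $J+1$ segments, so there are $SN^{o(1)}$ removals.

\emph{Failures.} A failure costs $kN^{o(1)}$, including the unsuccessful step 5 that may precede it and the call to \texttt{Rebuild}$(0)$. It halves $I$. Hence there are $O(\log N)$ failures per request and per increase of $\hat\nu$. Since each increase adds $k$ to $\Psi$, failures and initializations cost $SN^{o(1)}$ in total.

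\emph{Repairs.} For $j\ge1$, the demand $r_j$ vanishes just after a rebuild of a level less than $j$. Each later removal from such a level adds at most two vertices to its support. Whenever level $j$ is rebuilt we have $n_j\le k\Lambda^{-j}$, because a repair restores this inequality for all $j$. We obtain $r_j$ as the divergence of the segments being discarded and of those removed since the last rebuild, and charge this to their creation. So \texttt{Rebuild}$(j)$ costs $\lceil k\Lambda^{-j}\rceil N^{o(1)}$, and this also holds for $j=0$.

If \texttt{Repair} chooses $j<J$, then $n_{j+1}>k\Lambda^{-j-1}$, and this counter is reset. We charge $\Lambda N^{o(1)}$ to each removal that it counted. A removal is charged at most once per level. If \texttt{Repair} chooses $j=J$, the cost is $N^{o(1)}$, which we charge to the latest removal. The total is $SN^{o(1)}$.

\emph{Successful shortenings.} We always have $\opt(d-\mu a)\le N^{O(1)}$. By (\ref{eq:rebuild}) and induction on $j$, we get $W_j\le(2\gamma)^{j+1}N^{O(1)}=N^{O(1)}$. A nonzero $W_j$ is at least $\ell_0$. Apart from failures and initializations, $W_j$ increases only when \texttt{Repair} chooses level $j$. Each of these events is therefore followed by $O(\log N)$ successful shortenings of level $j$, and each shortening obeys the cost bound already charged for that event.

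Every iteration is a move, a successful shortening or a failure, so the running time follows. The bound on $W_j$ also shows that all inputs to Fact~\ref{fact:static} are multiples of $N^{-O(1)}$ bounded by $N^{O(1)}$. Lengths are rounded at each refresh and $\delta$ and $\omega$ are powers of two, so encoding lengths do not compound.

It remains to prove (\ref{eq:post}). Let $t'\ge N^{-10}/2$ be the total advance of the clock during the request. Let $\bar\mu$ be the average of $\mu$ over the pushes, weighted by $\delta$. Then $\partial x$ has changed by $t'(d-\bar\mu a)$. The arcs with exactly one end in a final component $K$ have never been free, so by (I2) each has changed by at most $2U$. Hence
\[
|d(K)-\bar\mu a(K)|\le 2UN/t'\le4N^{15}\le N^{16}.\tag*{\qed}
\]

\section{Proof of Theorem~\ref{thm:flow}}\label{app:flow}
An arc $(i,j)$ with finite capacity $q$ and cost $c$ can be replaced by a new vertex $v$ of supply $-q$ and two uncapacitated arcs: $(i,v)$ of cost $c$, and $(j,v)$ of cost $0$. The supply of $j$ is increased by $q$. We therefore consider
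\[
\min\{c^\top f:\ \partial f=b,\ f\ge0\},
\]
whose dual maximizes $b^\top y$ over potentials with nonnegative slacks. If the graph is disconnected, we temporarily join its components by bridges of cost zero. These carry no flow in any feasible solution. Let $n$ be the number of vertices.

\subsection{Computation of an Optimal Potential}
\begin{lemma}\label{lem:dual}
An optimal potential can be computed in $m^{1+o(1)}$ operations.
\end{lemma}
\begin{proof}
Let $f^*$ be an optimal flow. Shortest path distances in its residual graph give an optimal integer potential $y$ with $\|y\|_\infty\le n\|c\|_\infty$. Take $N\ge n\|c\|_\infty$ and divide $c$ and $y$ by $N$. Then $y$ is admissible, and $f^*$ is supported on tight arcs.

Start with $Z=\emptyset$. Let $B=\max_K|b(K)|$ over the components of $(V,Z)$. While $B>0$, put $\beta=B/N^{40}$. At one vertex of each component with $|b(K)|\ge\beta$, let $d$ be $b(K)/\beta$ rounded toward zero. This rounding takes $O(\log N)$ operations by binary search. Adjust one of these entries, by at most $n$, so that $d$ has sum zero. Serve $(d,0)$.

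The request is valid. Indeed, adding a signed flow on $Z$ to $f^*/\beta$ concentrates the divergence of each component on one vertex, and the result is within $2n$ of $d$ in $\ell_1$-norm. By (\ref{eq:post}), the next value of $B$ is at most $(N^{16}+2n)\beta\le N^{-23}B$. After two requests it is less than $\beta$. So a component takes part in at most two requests before it is merged. At most $2n$ components ever exist, so by induction the total size never exceeds $4n$. A union-find structure and a heap produce the requests in $O(n\log^2N)$ operations.

At the end, $b(K)=0$ for all components. Let $y'$ be any potential with nonnegative slacks that is tight on $Z$. Then $y'-y$ is constant on each component, so $b^\top y'=b^\top y$ and $y'$ is optimal. To find such a $y'$, add the reverse of each arc of $Z$ with the opposite cost, add a sink with an arc of cost zero from every vertex, and take shortest directed distances to the sink. There is no negative cycle, since $y$ exists. The distances can be read along the support of a minimum cost flow sending one unit from every vertex to the sink, which Fact~\ref{fact:static} provides.
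\end{proof}

\subsection{Recovery of the Flow}
The \emph{cycle rank} $\chi$ of a graph is its number of edges minus the size of a spanning forest. The next lemma uses the greedy procedure of \citet{althofer}. Removing cycles by giving them nonzero cost is an idea used for matchings by \citet{fgt}.

\begin{lemma}\label{lem:pack}
In $m^{1+o(1)}$ operations, one can find at least $\chi/m^{o(1)}$ edge-disjoint undirected cycles.
\end{lemma}
\begin{proof}
Repeatedly delete vertices of degree at most one, suppress vertices of degree two, and output and delete components that are cycles. Split vertices of degree greater than three into paths. What remains is a cubic multigraph with $n'$ vertices and $3n'/2$ edges. Its cycle rank is at most $n'$, and equals $\chi$ minus the number of cycles already output.

There is $L=O(\log m)$ such that every multigraph with $n'$ vertices and at least $5n'/4$ edges has a cycle of length at most $L$ \citep{ahl}. Start from the graph with no edges, use unit lengths in Fact~\ref{fact:cover}, and scan the edges. A loop is output at once. If the ends of an edge have copies joined in $F$ by a path of length at most $\gamma L$, extract from this path a cycle through the edge, output it, and delete its other edges. Otherwise insert the edge.

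No insertion closes a cycle of length at most $L$, so fewer than $5n'/4$ edges remain. At least $n'/4$ edges have therefore been output, in edge-disjoint cycles of length at most $\gamma L+1$. These correspond to edge-disjoint closed trails of the original graph, each of which contains a cycle.
\end{proof}

To prove the theorem, apply Lemma~\ref{lem:dual} and delete the arcs that are not tight for the computed potential. By complementary slackness, the instance stays feasible, and all its feasible flows are optimal.

While $\chi>0$, apply Lemma~\ref{lem:pack}. Give cost $1$ to one arc of each cycle found, and cost $0$ to all other arcs. Compute an optimal potential for these costs and delete the arcs that are not tight. Feasibility is again preserved. Around each chosen cycle the signed sum of the slacks is $\pm1$, so the cycle loses an arc. As the cycles are edge-disjoint, $\chi$ drops by at least their number. After $m^{o(1)}$ repetitions the graph is a forest. The flow that routes $b$ on a forest is unique, hence nonnegative, and it is found in linear time.

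Maximum flow is the special case of a circulation with one return arc of cost $-1$. The smallest and largest minimum cuts are found by searching its residual graph. \qed

\section{Proofs for the Proximal Operator}\label{app:prox}
\subsection{Proof of Lemma~\ref{lem:level}}
(a) By symmetry, assume $u\ge0$, and let $w=(z)_+$. For each $j$ with $z_j<0$, multiply all the $\xi^g_j$ by $u_j/(u_j-z_j)\in[0,1)$. The new vectors sum to $u-w$. If $w_g\ne0$, then $\xi^g$ is unchanged. If $w_g=0$, it has $\ell_1$-norm at most $q_g$. In both cases it is a subgradient of $q_g\|\cdot_g\|_\infty$ at $w$, so $w$ is optimal.

(b) By (\ref{eq:kkt}), every set $S$ of variables satisfies
\[
u(S)-\theta|S|-\sum_{g:\,g\cap S\ne\emptyset}q_g\ \le\ \sum_{j\in S}(z_j-\theta),
\]
with equality for upper level sets of $z$. Hence $\{z>\theta\}$ and $\{z\ge\theta\}$ are the smallest and largest maximizers of the left side. Maximizing it is a minimum cut problem. The capacities are $(u_j-\theta)_+$ from the source to $j$, $(\theta-u_j)_+$ from $j$ to the sink, $\infty$ from $j$ to each $g\ni j$, and $q_g$ from $g$ to the sink.

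(c) If $g$ meets $S^+$, then $\xi^g$ is supported in $S^+$. If $g\not\subseteq S^-$, then $\xi^g$ vanishes on $S^-$. Thus (\ref{eq:kkt}) restricts to both subproblems. \qed

\subsection{Analysis of a Pass}
Let $f^*$ be the flow that equals $\xi_j^g$ on $(j,g)$, $(z_j-\theta^*)_+$ on $(j,\top)$, $(\theta^*-z_j)_+$ on $(\bot,j)$, and zero on $(\top,\bot)$. By (\ref{eq:kkt}), it is nonnegative and supported on tight arcs of cost zero. Its divergence equals $b-\theta^*a$ outside $\{\top,\bot\}$.

\begin{lemma}\label{lem:near}
If all free arcs are tight, then $|\theta^*-\theta_0|\le nB$.
\end{lemma}
\begin{proof}
The set $R=\{v:y_v=\tau\}$ is a union of inner clusters, and $a(R)\ge1$. The flow $f^*$ does not cross its boundary, so $b(R)=\theta^*a(R)$. Therefore
\[
|\theta^*-\theta_0|\,a(R)\le\sum_{K\subseteq R}|b(K)-\theta_0a(K)|\le B\,(a(R)+|\G|)\le nB\,a(R).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:round}
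Before the first wrong guess of a pass, all requests are valid, and each round divides $B$ by at least $N^{23}$. These rounds take $m^{1+o(1)}$ operations in total.
\end{lemma}
\begin{proof}
We argue by induction on the rounds.

\emph{Validity.} For every inner cluster, active or not, $d(K)$ is within $1$ of $(b(K)-\theta_0a(K))/\beta$. We have $\|d\|_1\le2nN^{40}$ and $\|\tilde a\|_1\le4p$. The vector $\tilde a$ has sum zero. Since $y$ is constant on clusters, $\tilde a^\top y=2\sum_jy_j-p=0$.

In a full round, let $\mu^*$ be an integer nearest to $(\theta^*-\theta_0)/(2\beta)$. By Lemma~\ref{lem:near}, $|\mu^*|\le N^{42}$. In a light round, let $\mu^*=0$. In both cases $|\theta^*-\theta_0-2\beta\mu^*|\le\beta$, using the guess in the second case.

Add to $f^*/\beta$ a signed flow on $Z$ with two effects. It concentrates the divergence of each inner cluster on its representative. On the component of $\top$ and $\bot$, it makes the divergence agree with $d-\mu^*\tilde a$ everywhere except at $\bot$. The error at an inner cluster is at most $1+a(K)$. The errors sum to zero, so their $\ell_1$-norm is at most $4n$. The request is valid.

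\emph{Decrease of $B$.} Put $\bar\theta=\theta_0+2\beta\bar\mu$ in a full round, and $\bar\theta=\theta_0$ in a light round. Each new inner cluster $K$ is a component of $(V,Z)$. By (\ref{eq:post}),
\[
|b(K)-\bar\theta a(K)|\le(N^{16}+n)\beta .
\]
All the means, and hence their median, are within this distance of $\bar\theta$. So the new value of $B$ is at most $2(N^{16}+n)\beta\le N^{-23}B$.

\emph{Size of the requests.} Fix a round. Say that one of its inner clusters \emph{dies} if it is merged during this round or the next, and let $D$ be the number that die. Two rounds later, all deviations are at most $N^{-46}B=\beta N^{-6}$. So every active cluster that is not weighted dies.

Suppose that an active weighted cluster survives. The means of all surviving weighted clusters are within $2\beta N^{-6}$ of its mean, so they lie strictly on one side of the median $\theta_0$. Then at least $k_1/2$ weighted clusters die. Whether or not this happens, $k_0\le2D$.

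At most $2n$ clusters ever exist, and each dies in at most two rounds. Bounding the last two rounds by $n$ each, we get $\sum k_0\le10n$ over any initial sequence of rounds. After the first two rounds, a request has size at most $3k_0+2\le5k_0$. The total size is therefore at most $52n\le N$, and Proposition~\ref{prop:core} applies. Balanced search trees, on the means and on the values $|b(K)|$, provide $\theta_0$, $B$ and the active clusters in logarithmic time per item.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:median}}
Run Algorithm~\ref{alg:pass}, initially with $Z=\{(\top,\bot)\}$, and record the order in which arcs enter $Z$. Abort the pass if it meets an undefined operation, or exceeds the bounds on time or on the size of numbers that hold for valid requests. By Lemma~\ref{lem:round}, this cannot happen before a wrong guess has been recorded.

Sort the endpoints of the guessed intervals. By Lemma~\ref{lem:level}(b) and Theorem~\ref{thm:flow}, we can compare $\theta^*$ with any number in $m^{1+o(1)}$ operations. A binary search with $O(\log m)$ comparisons thus determines which guesses are wrong. If none is, the pass ended with $B=0$, and $\theta_0=\theta^*$ by Lemma~\ref{lem:near}.

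Otherwise, let $Z$, $\theta_0$, $B$, $\beta$, $k_0$ and $k_1$ refer to the start of the round with the first wrong guess. All arcs of $Z$ are tight, $k_0<k_1/2$, and $|\theta^*-\theta_0|>\beta$. Start a new pass from this $Z$. Its first two rounds are full, hence valid. If it has not finished by then, its largest deviation after them is $B'\le N^{-46}B\le\beta/N^2$.

Let $K$ be a weighted cluster at that moment. By Lemma~\ref{lem:near}, its mean is within $(n+1)B'$ of $\theta^*$. If $K$ were a union of clusters that were inactive at the wrong guess, its mean would be within $n\beta/N^2$ of $\theta_0$. This would give $|\theta^*-\theta_0|\le(2n+1)\beta/N^2<\beta$, a contradiction. So each weighted cluster contains one of the $k_0$ active clusters, and fewer than $k_1/2$ weighted clusters remain.

The number of weighted clusters never increases, and the new pass makes its first guess only after these two rounds. Hence $k_1$ is halved from one restart to the next. There are $O(\log m)$ passes, each taking $m^{1+o(1)}$ operations. \qed

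\subsection{Proofs of Theorem~\ref{thm:prox} and Corollary~\ref{cor:tv}}
To solve (\ref{eq:aux}), compute $\theta^*$ by Proposition~\ref{prop:median}, and then the sets $S^+$ and $S^-$ for $\theta=\theta^*$. Set $z_j=\theta^*$ outside these sets, discard the added variable if there is one, and recurse by Lemma~\ref{lem:level}(c). Each subproblem has at most $p/2$ variables, and the sizes of the two subproblems sum to at most $m$. The recursion has depth $O(\log m)$, so it takes $m^{1+o(1)}$ operations.

The input enters only through sums of the $u_j$ and $q_g$, division of such sums by integers $N^{O(1)}$, additions of the results, and comparisons. Encoding lengths therefore stay polynomial. Lemma~\ref{lem:level}(a) now gives Theorem~\ref{thm:prox}.

For the corollary, write $|w_i-w_j|=2\max(w_i,w_j)-w_i-w_j$ and absorb the linear terms into $u$. This turns the first problem into (\ref{eq:aux}).

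In the second problem, the solution $w$ satisfies $\|w\|_\infty\le\|u\|_\infty$, since clipping preserves the constraints. The Lagrange multipliers form a nonnegative flow routing $u-w$. After cycles are cancelled, each multiplier is at most $M=1+2p\|u\|_\infty$. Hence $w$ also solves the problem in which each constraint is replaced by the penalty $M(w_i-w_j)_+=M\max(w_i,w_j)-Mw_j$. This is again of the form (\ref{eq:aux}). \qed

\end{document}
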